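# A symplectic exotic $S^2\times S^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a closed symplectic 4-manifold that is homeomorphic but not diffeomorphic to $S^2\times S^2$. It is a symplectic sum of three rational surfaces along configurations of intersecting spheres. One summand has an abelian complement group, and the gluing forces the fundamental group of the sum to be trivial.

## 1. Introduction

**Previous results.** Akhmedov [1] constructed a symplectic exotic $\mathbb{CP}^2\#5\overline{\mathbb{CP}}{}^2$ as a symplectic sum of non-simply connected manifolds. The method was extended to $\mathbb{CP}^2\#3\overline{\mathbb{CP}}{}^2$ by Akhmedov–Park [3] and Baldridge–Kirk [6], and to $\mathbb{CP}^2\#2\overline{\mathbb{CP}}{}^2$ by Akhmedov–Park [4]. The last example has $b_2=3$, the smallest value previously known for a simply connected exotic symplectic 4-manifold.

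In signature zero, Baykur–Hamada [9] obtained symplectic exotic copies of $\#_{11}(S^2\times S^2)$ and $\#_9(\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2)$. Baykur [8] recently reduced both numbers to three, so that $b_2=6$.

Nonstandard symplectic manifolds with the cohomology of $S^2\times S^2$ appear in [2, 5, 11, 14]. Baykur [7] proved that the candidates in [5, 11] are aspherical, and he records the existence of an exotic $S^2\times S^2$ as open (Problem 4.3(b) of the K3 list).

Exotic 4-spheres have recently been announced [19]. The preprint [23] derives, conditionally, non-symplectic exotic structures on $S^2\times S^2$ by connected sum with homotopy spheres. We use neither of these works, and our example is not such a connected sum.

**Theorem.** *There is a closed symplectic 4-manifold $(X,\omega)$ with the following properties.*

1. *$X$ is homeomorphic to $S^2\times S^2$.*
2. *The canonical class $K_X$ equals $[\omega]$, and is Poincaré dual to a connected symplectic surface of genus 9 and self-intersection 8.*
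3. *$X$ is not diffeomorphic to $S^2\times S^2$, nor to $(S^2\times S^2)\#\Theta$ for any homotopy 4-sphere $\Theta$.*

**Method.** The key idea comes from [1]. There, one summand has an abelian complement group. The gluing imposes its commutation relations on the other summand, and the whole group collapses. Here the abelian piece is the complement of four lines in $\mathbb{CP}^2$, which is Mikhalkin's four-dimensional pair of pants [17]. Its logarithmic Chern numbers $(c_1^2,c_2)$ are $(1,1)$, so it contributes negative signature. We compensate with the moduli space $\mathcal M_{0,5}$, whose numbers are $(5,2)$, and add a product of two pairs of pants:
$$(1,1)+(5,2)+(2,1)=(8,4).$$

The gluing is a form of the symplectic sum [13, 15] along intersecting surfaces. Sums of this kind go back to McDuff–Symington [16] and Symington [21]; see also [10]. We construct the version we need in Section 3.

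Besides standard neighborhood theorems and Moser's argument, we use three results.

- (Zariski [22].) The complement of four general lines in $\mathbb{CP}^2$ has abelian fundamental group, generated by the meridians.
- (Freedman [12].) Closed simply connected smooth 4-manifolds with isomorphic intersection forms are homeomorphic.
- (The symplectic Thom conjecture, proved in [18, 20].) A connected embedded symplectic surface in a closed symplectic 4-manifold minimizes genus in its homology class.

## 2. The gluing data

### 2.1. Blocks

A *block* is one of the following three complex surfaces $V$, together with a normal crossing divisor $\Delta_V$. The components of $\Delta_V$ are its *sides*, and their intersection points are its *corners*. Put $V^\circ=V\setminus\Delta_V$.

- $P=\mathbb{CP}^2$. The sides are four general lines $L_1,\dots,L_4$, of square $1$. There are 6 corners.
- $Q=\mathbb{CP}^1\times\mathbb{CP}^1$. The sides are three fibers $A_1,A_2,A_3$ of one ruling and three fibers $B_1,B_2,B_3$ of the other, all of square $0$. There are 9 corners.
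- $M$ is the blow-up of $\mathbb{CP}^1\times\mathbb{CP}^1$ at $(0,0),(1,1),(\infty,\infty)$. The sides are the three exceptional curves and the proper transforms of the diagonal and of the six fibers through these points. All ten have square $-1$. There are 15 corners.

The surface $M$ is the quintic del Pezzo surface $\overline{\mathcal M}_{0,5}$, where $(x,y)\in M^\circ$ corresponds to the five points $(0,x,y,1,\infty)$. Let $D_{ij}$ be the side on which points $i$ and $j$ collide. Distinct sides $D_{ij}$ and $D_{kl}$ meet exactly when $\{i,j\}\cap\{k,l\}=\emptyset$. The symmetric group $\mathfrak S_5$ acts on $M$ and permutes the indices.

In every block, each side is a sphere containing exactly three corners. Therefore
$$\chi(P^\circ)=3-8+6=1,\qquad \chi(Q^\circ)=4-12+9=1,\qquad \chi(M^\circ)=7-20+15=2. \tag{1}$$

### 2.2. Seams and words

We match the twenty sides in ten ordered pairs, called *seams*. A seam $e:D\to D'$ has *tail* $D$ and *head* $D'$. The letter $e^{-1}$ has tail $D'$ and head $D$.

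**Table 1.**

| seam | $D\to D'$ | $D^2+D'^2$ | its weights in Table 2 |
|---|---|---|---|
| $t$ | $D_{45}\to D_{23}$ | $-2$ | $1,-1,2$ |
| $k$ | $A_3\to L_4$ | $1$ | $1,1,-3$ |
| $\ell_1$ | $D_{12}\to L_1$ | $0$ | $1,1,-2$ |
| $\ell_2$ | $D_{14}\to L_2$ | $0$ | $1,1,-2$ |
| $\ell_3$ | $D_{15}\to L_3$ | $0$ | $0,0,0$ |
| $a_1$ | $D_{24}\to A_1$ | $-1$ | $2,0,-1$ |
| $a_2$ | $D_{25}\to A_2$ | $-1$ | $0,0,1$ |
| $b_1$ | $D_{34}\to B_1$ | $-1$ | $1,2,-2$ |
| $b_2$ | $D_{35}\to B_2$ | $-1$ | $1,0,0$ |
| $b_3$ | $D_{13}\to B_3$ | $-1$ | $2,0,-1$ |

Table 2 lists eight cyclic words, with an integer *weight* $w_i$ on the $i$-th letter. The $i$-th corner of a word is the intersection of the head of its $i$-th letter with the tail of the next letter.

**Table 2.**

| | word | weights | corners, in order |
|---|---|---|---|
| $f_1$ | $b_1\,k\,\ell_1^{-1}$ | $1,1,1$ | $B_1A_3,\ L_4L_1,\ D_{12}D_{34}$ |
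| $f_2$ | $b_2\,k\,\ell_2^{-1}$ | $1,1,1$ | $B_2A_3,\ L_4L_2,\ D_{14}D_{35}$ |
| $f_3$ | $t\,\ell_2\,\ell_1^{-1}$ | $1,1,1$ | $D_{23}D_{14},\ L_2L_1,\ D_{12}D_{45}$ |
| $f_4$ | $\ell_1\,\ell_3^{-1}a_1\,b_2^{-1}$ | $-2,0,2,0$ | $L_1L_3,\ D_{15}D_{24},\ A_1B_2,\ D_{35}D_{12}$ |
| $f_5$ | $\ell_2\,\ell_3^{-1}b_1\,a_2^{-1}$ | $-2,0,2,0$ | $L_2L_3,\ D_{15}D_{34},\ B_1A_2,\ D_{25}D_{14}$ |
| $f_6$ | $b_1\,a_1^{-1}b_3\,a_2^{-1}$ | $-2,0,2,0$ | $B_1A_1,\ D_{24}D_{13},\ B_3A_2,\ D_{25}D_{34}$ |
| $f_7$ | $b_2\,a_2^{-1}b_3\,a_1^{-1}$ | $0,1,0,-1$ | $B_2A_2,\ D_{25}D_{13},\ B_3A_1,\ D_{24}D_{35}$ |
| $f_8$ | $t\,t\,\ell_3\,k^{-1}b_3^{-1}$ | $-1,2,0,-3,-1$ | $D_{23}D_{45},\ D_{23}D_{15},\ L_3L_4,\ A_3B_3,\ D_{13}D_{45}$ |

The construction uses three properties of these tables.

**(G1)** Each of the 30 corners occurs exactly once. Hence each seam $D\to D'$ occurs three times, and its occurrences match the three corners on $D$ bijectively with those on $D'$.

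**(G2)** The three weights of a seam $D\to D'$ add up to $-(D^2+D'^2)$.

**(G3)** For each word there is a cyclic sequence of vectors $n_i\in\mathbb Z^2$, going once counterclockwise around the origin, such that
$$\det(n_i,n_{i+1})=1,\qquad n_{i-1}+w_in_i+n_{i+1}=0. \tag{2}$$
We use the following vectors.

| words | $n_1,n_2,\dots$ |
|---|---|
| $f_1,f_2,f_3$ | $(1,0),(0,1),(-1,-1)$ |
| $f_4,f_5,f_6$ | $(1,0),(0,1),(-1,0),(2,-1)$ |
| $f_7$ | $(1,0),(0,1),(-1,-1),(0,-1)$ |
| $f_8$ | $(1,0),(0,1),(-1,-2),(0,-1),(1,-1)$ |

## 3. The symplectic sum

### 3.1. Preparing the blocks

Let $\Lambda_V=K_V+\Delta_V$. This is the class of a line on $P$, the class of bidegree $(1,1)$ on $Q$, and $-K_M$ on $M$. It is very ample and has degree one on every side.

Choose a smooth curve $Z_V\in|\Lambda_V|$ missing the corners. It meets each side once, transversally. For $V=P,Q,M$ its genus is $0,0,1$ and its square is $1,2,5$, respectively. Call the double points of $\Delta_V\cup Z_V$ *special points*. Each side contains four of them.

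At each special point choose holomorphic coordinates $\zeta$ in which the two branches are the axes. There is a Kähler form $\omega_V$ in the class $\Lambda_V$ that is standard near each special point, after rescaling $\zeta$. To obtain it, start with any Kähler form in this class. Choose a local potential $\varphi$ with $\varphi(0)=0$ and $\varphi\ge 2c|\zeta|^2$, where $c>0$. Replace it by a regularized maximum of $\varphi$ and $c|\zeta|^2+\delta$, with $\delta>0$ small. Every side has $\omega_V$-area one.

At a special point $D\cap E$, write the coordinate vanishing on $D$ as $\sqrt{h_D/\pi}\,e^{2\pi i\theta_D}$, with $\theta_D\in\mathbb R/\mathbb Z$, and likewise for $E$. Then
$$\omega_V=dh_D\wedge d\theta_D+dh_E\wedge d\theta_E. \tag{3}$$
The $\theta_D$-circle is a meridian of $D$, and $(h_E,\theta_E)$ are polar coordinates on $D$.

By the relative symplectic neighborhood theorem, a neighborhood of a side $D$ is a disc bundle with symplectic form
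$$\operatorname{pr}^*(\omega_V|_D)+d(h_D\alpha_D). \tag{4}$$
Here $\alpha_D$ is a connection form on the normal circle bundle. Near the special points, the model agrees with the chosen charts and $\alpha_D=d\theta_D$.

Now replace each side by its normal circle bundle, placed at $h_D=0$. This compactifies $V^\circ$ to a manifold with corners $W_V$. By (3) and (4), the symplectic form extends nondegenerately to $W_V$. Each side $D$ gives a boundary face $Y_D$, which is a circle bundle over a compact pair of pants. Each corner gives a torus with a neighborhood $[0,\epsilon)^2\times T^2$ carrying the form (3).

### 3.2. Gluing at the corners

For each word $f$ take
$$U_f=\{\xi\in\mathbb R^2:|\xi|<\epsilon'\}\times(\mathbb R^2/\mathbb Z^2),$$
with $\epsilon'$ small, angle coordinates $\vartheta$, and symplectic form $d(\xi\cdot d\vartheta)$. Let $T_f=\{\xi=0\}$, a Lagrangian torus.

The sector $\{\xi\cdot n_i\le0\le\xi\cdot n_{i+1}\}$ is the cone on $n_i,n_{i+1}$ rotated by a right angle. By (G3), these sectors tile the plane.

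Let the $i$-th corner of $f$ be $E\cap D$, where $E$ is the head of letter $i$ and $D$ is the tail of letter $i+1$. Identify a neighborhood of its torus in $W_V$ with the part of $U_f$ over the $i$-th sector by
$$h_E=-\xi\cdot n_i,\qquad h_D=\xi\cdot n_{i+1},\qquad \vartheta=-\theta_E\,n_i+\theta_D\,n_{i+1}. \tag{5}$$
This is a symplectomorphism, because $n_i,n_{i+1}$ is an integral basis and $\xi\cdot d\vartheta=h_E\,d\theta_E+h_D\,d\theta_D$.

Consider a letter $D\to D'$ of weight $w$, preceded by the corner $E\cap D$ and followed by the corner $D'\cap E'$. By (2) and (5), the two coordinate systems, extended linearly across their common boundary, are related by
$$h_{D'}=-h_D,\qquad \theta_{D'}=-\theta_D-w\theta_E,\qquad h_{E'}=h_E-wh_D,\qquad \theta_{E'}=\theta_E. \tag{6}$$
These equations are symmetric in the primed and unprimed variables. So the direction in which a word crosses a seam does not matter.

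### 3.3. Gluing along the seams

Fix a seam $D\to D'$. Match the corners on $D$ and $D'$ by (G1), and match the two remaining special points with each other. At that last pair we also prescribe (6), with $w=0$ and with $E,E'$ the relevant curves $Z_V$.

The spheres $D$ and $D'$ have equal area. By Moser's argument there is a symplectomorphism $\phi:D\to D'$ that realizes the matching and is the identity in the polar coordinates near each special point.

We lift $\phi$ to a bundle map $\psi:Y_D\to Y_{D'}$ that reverses the circle action and agrees with (6), at $h_D=0$, near the special points. Such a lift is the same as a unit section $v\otimes\psi(v)$ of $\nu_D\otimes\phi^*\nu_{D'}$ away from the corners, where $\nu$ denotes the normal bundle.

Near a special point, (6) prescribes the phase of this section to be $\theta_D+\theta_{D'}=-w\theta_E$. Its index there is $-w$. The prescribed sections extend over the rest of $D$ exactly when their indices add up to the Euler number $D^2+D'^2$. This is (G2), so $\psi$ exists. It preserves the restrictions of the symplectic forms, since these are pulled back from $D$ and $D'$.

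Choose such a map for each seam, and define
$$X=(W_P\sqcup W_Q\sqcup W_M)/(v\sim\psi(v)).$$
Everything below holds for any such choices. The space $X$ is the disjoint union of the three open blocks $V^\circ$, ten open *walls*, and the eight tori $T_f$. Each wall is diffeomorphic to the product of a circle and an open pair of pants.

**Proposition 1.** *$X$ is a closed connected symplectic 4-manifold with $\chi(X)=4$ and $[\omega]^2=8$. It contains a connected symplectic surface $\Sigma$ of genus 9, with $\Sigma^2=8$ and area 8.*

*Proof.* By (G1) and the choice of the maps $\psi$, a neighborhood of $T_f$ in $X$ is $U_f$. It remains to give compatible symplectic charts along the open walls.

On the tail side of a wall use the collar (4), with $h_D\ge0$. We claim that $\psi$ extends to a symplectic identification of the same model, for small $h_D\le0$, with a collar on the head side, and that this extension can be taken to be (6) near the special points.

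This is the usual relative collar argument. The form $\psi_*\alpha_D$ takes the value $-1$ on the generator of the circle action on $Y_{D'}$. It is therefore the restriction of $\iota_v\omega$ for an outward-pointing vector field $v$ along the open face. This condition on $v$ is convex, so we may take $v=\partial/\partial h_D$ in the charts (6). Extend these charts to a collar of the open face with normal derivative $v$.

The model form and the given form now agree at all points of the face. They also agree throughout the collar near the special points. Integrating their difference along the collar lines gives a primitive that vanishes in both places. Moser's argument proves the claim. Thus $X$ is a closed symplectic manifold, and it is clearly connected.

The walls and tori have Euler characteristic zero, so (1) gives $\chi(X)=4$. Also $\int_X\omega^2=\sum_V\Lambda_V^2=8$.

In $W_V$ the curve $Z_V$ becomes a surface with one boundary circle for each side. By (6) with $w=0$, the three surfaces join smoothly to form a closed connected symplectic surface $\Sigma$. It has area $1+2+5=8$, and
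$$\chi(\Sigma)=(2-4)+(2-6)+(0-10)=-16 .$$
So its genus is 9.

Finally, choose a generic normal vector field on each $Z_V$ which, near each special point $Z_V\cap D$, is the real coordinate vector field in the direction of $D$. These fields match under the gluing. Counting their zeros gives $\Sigma^2=\sum_V Z_V^2=8$. ∎

## 4. The groups of the blocks

The *side group* of $D$ is the image of $\pi_1(Y_D)$ in $\pi_1(W_V)=\pi_1(V^\circ)$. It is defined up to conjugacy.

Since $Y_D$ is a trivial circle bundle over a pair of pants, the side group has three generators. One is the meridian of $D$, which is central in it. The other two are meridians of any two sides meeting $D$, based along an embedded arc in $D$ that joins the two corners and avoids the third.

The closure in $M$ of the real triangle $\{0<x<y<1\}$ is a pentagon. Its edges lie, in cyclic order, on
$$D_{12},\quad D_{45},\quad D_{23},\quad D_{15},\quad D_{34}.$$
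These are the curve $x=0$, the exceptional curve over $(0,0)$, the curve $x=y$, the exceptional curve over $(1,1)$, and the curve $y=1$. Use the contractible interior of the pentagon as base point, and let $g_{12},g_{45},g_{23},g_{15},g_{34}$ be the meridians at its edges. Any three cyclically consecutive meridians generate the side group of the middle side.

**Lemma 2.** *These five meridians generate $\pi_1(M^\circ)$.*

*Proof.* Projection to $y$ is a fiber bundle $M^\circ\to\mathbb C\setminus\{0,1\}$ with fiber $\mathbb C\setminus\{0,y,1\}$. The images of $g_{45}$ and $g_{34}$ generate the group of the base.

Take $y$ real and slightly less than 1. The group of the fiber is generated by $g_{12}$ and by loops in a small disc containing $y$ and $1$. The latter loops lie in a small ball about $(1,1)$. Hence they belong to the side group $\langle g_{23},g_{15},g_{34}\rangle$ of $D_{15}$. ∎

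**Lemma 3.** *Let $\rho$ be a homomorphism from $\pi_1(M^\circ)$ to any group. Call a side abelian if its side group has abelian image.*

*(a) If $i,j,l$ are distinct and $D_{ij},D_{jl}$ are abelian, then $D_{il}$ is abelian.*

*(b) If all sides are abelian, then $\rho$ has abelian image.*

*Proof.* (a) By the $\mathfrak S_5$-symmetry, assume the two sides are $D_{12}$ and $D_{23}$. Their side groups are $\langle g_{34},g_{12},g_{45}\rangle$ and $\langle g_{45},g_{23},g_{15}\rangle$. By Lemma 2, $\rho(g_{45})$ is central in the image of $\rho$.

The side group of $D_{13}$ is generated by its own central meridian, a conjugate of $g_{45}$, and one further element. Its image is therefore abelian.

(b) Any two of the five generators lie among three consecutive ones, so their images commute. ∎

**Lemma 4.** *The group $H_1(V^\circ)$ is generated by the images of:*

- *any one side group, if $V=P$;*
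- *the side groups of any $A_i$ and any $B_j$, if $V=Q$;*
- *the side groups of any side $D$ and of two distinct sides meeting $D$, if $V=M$.*

*Proof.* For $P$, each side group contains meridians of all four lines. For $Q$, the group $\pi_1(Q^\circ)$ is a product of two free groups. The side group of $A_i$ contains one factor and that of $B_j$ contains the other. For $M$, by symmetry the three sides are $D_{45},D_{12},D_{23}$, and their groups contain all five generators of Lemma 2. ∎

## 5. $X$ is simply connected

Put $G=\pi_1(X)$.

### 5.1. Each block has abelian image

The two sides of a seam have conjugate images in $G$. Since $\pi_1(P^\circ)$ is abelian, the seams $\ell_1,\ell_2,\ell_3$ show that $D_{12},D_{14},D_{15}$ are abelian for the map $\pi_1(M^\circ)\to G$. By Lemma 3(a), so is $D_{45}$. The seam $t$ then shows that $D_{23}$ is abelian.

The pairs $12,14,15,23$ form a connected graph on $\{1,\dots,5\}$. By Lemma 3(a) all sides of $M$ are abelian, and by Lemma 3(b) the image of $\pi_1(M^\circ)$ is abelian.

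The seams $k$ and $b_1$ now show that the side groups of $A_3$ and $B_1$ have abelian images. Hence both factors of $\pi_1(Q^\circ)$ have abelian image, and so does their product.

### 5.2. The images lie in one abelian normal subgroup

We work in the universal cover $\widetilde X$, with deck group $G$. This avoids choices of base paths.

A *$V$-chamber* is a component $C$ of the preimage of $V^\circ$. Its stabilizer $G(C)$ is a conjugate of the image of $\pi_1(V^\circ)$, so it is a finitely generated abelian group.

For a side $D$ of $V$, the group $G(C)$ acts transitively on the lifted walls that bound $C$ along $D$. Since $G(C)$ is abelian, these walls all have the same stabilizer, which we denote by $G(C,D)\subset G(C)$. Lemma 4 gives collections of these subgroups that generate $G(C)$.

Write $C\xrightarrow{e}C'$ if some lift of the wall of $e$ has $C$ on its tail side and $C'$ on its head side. We use the following facts.

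**(C1)** If $C\xrightarrow{e}C'$ and $e:D\to D'$, then $G(C,D)=G(C',D')$.

**(C2)** $G$ is transitive on the lifts of each wall. So an inclusion or index relation between equivariantly defined subgroups holds across every $e$-wall if it holds across one.

**(C3)** If $C\xrightarrow{e}C'$ and $G(C')\subset G(C)$, then $C$ is the only chamber with an $e$-arrow to $C'$. Indeed, $G(C')$ is transitive on such chambers and fixes $C$.

**(C4)** The chambers around a lift of $T_f$ form a closed chain spelling the word $f$. After a deck transformation, any one position in the chain can be occupied by any prescribed chamber of the correct type.

**Proposition 5.** *All $M$-chambers have the same stabilizer $N$. It is an abelian normal subgroup of $G$ containing the stabilizer of every chamber.*

*Proof.* Fix a $P$-chamber $p$. By Lemma 4, $G(p)=G(p,L_i)$ for every $i$. By (C1), $G(p)$ lies in the stabilizer of every adjacent chamber. By (C3) there are unique chambers $q,m_1,m_2,m_3$ with
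$$q\xrightarrow{k}p,\qquad m_i\xrightarrow{\ell_i}p .$$

*Step 1.* Apply (C4) at $p$ to the words $f_1,f_2,f_3$. The uniqueness just noted gives
$$m_1\xrightarrow{b_1}q,\qquad m_2\xrightarrow{b_2}q,\qquad m_1\xrightarrow{t}m_2 .$$
For $i=1,2$, the group $G(q)$ is generated by $G(q,A_3)=G(p)$ and $G(q,B_i)$. Both lie in $G(m_i)$. Hence
$$G(p)\subset G(q)\subset G(m_1)\cap G(m_2). \tag{7}$$

The sides $D_{34}$ and $D_{45}$ meet $D_{12}$. So $G(m_1)$ is generated by
$$G(m_1,D_{12})=G(p),\qquad G(m_1,D_{34})=G(q,B_1),\qquad G(m_1,D_{45})=G(m_2,D_{23}).$$
All three lie in $G(m_2)$.

Similarly, $D_{35}$ and $D_{23}$ meet $D_{14}$. So $G(m_2)$ is generated by
$$G(m_2,D_{14})=G(p),\qquad G(m_2,D_{35})=G(q,B_2),\qquad G(m_2,D_{23})=G(m_1,D_{45}).$$
All three lie in $G(m_1)$. Thus $G(m_1)=G(m_2)$. By (C2), stabilizers agree across every $t$-wall.

*Step 2.* Apply (C4) at $p$ to $f_8$, $f_5$ and $f_4$. We obtain chambers $m',m'',q',q''$ with
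$$m''\xrightarrow{t}m'\xrightarrow{t}m_3,\qquad m''\xrightarrow{b_3}q, \tag{8}$$
$$m_3\xrightarrow{b_1}q',\qquad m_2\xrightarrow{a_2}q', \tag{9}$$
$$m_3\xrightarrow{a_1}q'',\qquad m_1\xrightarrow{b_2}q''. \tag{10}$$

By (8) and Step 1, $G(m_3)=G(m'')$, and this group contains $G(q,B_3)$. It also contains $G(p)=G(q,A_3)$. Therefore $G(q)\subset G(m_3)$.

By (7) and (C2), the first arrow of (9) gives $G(q')\subset G(m_3)$.

The sides $D_{35}$ and $D_{25}$ meet $D_{14}$. So $G(m_2)$ is generated by
$$G(m_2,D_{14})=G(p),\qquad G(m_2,D_{35})=G(q,B_2),\qquad G(m_2,D_{25})=G(q',A_2).$$
All three lie in $G(m_3)$, so $G(m_2)\subset G(m_3)$. These two groups are conjugate and finitely generated abelian, so they have the same rank. Hence the index
$$d=[G(m_3):G(m_2)]$$
is finite.

*Step 3.* By (7), (C2) and (C3), each $Q$-chamber $r$ receives a $b_1$-arrow from a unique $M$-chamber. Let $N(r)$ be the stabilizer of that $M$-chamber. This definition is equivariant, and $G(r)\subset N(r)$.

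We claim that for every arrow $m\xrightarrow{e}r$ from an $M$-chamber to a $Q$-chamber,
$$\begin{aligned}
&G(m)=N(r) &&\text{if } e=b_1\text{ or }b_2,\\
&G(m)\supset N(r)\text{ with index } d &&\text{if } e=b_3\text{ or }a_1,\\
&G(m)\subset N(r)\text{ with index } d &&\text{if } e=a_2 .
\end{aligned} \tag{11}$$
By (C2) it suffices to check one arrow of each type.

- For $b_1$ and $b_2$: we have $N(q)=G(m_1)=G(m_2)$.
- For $b_3$: in (8), $G(m'')=G(m_3)$ and $N(q)=G(m_2)$.
- For $a_1$: in (10), the case of $b_2$ gives $N(q'')=G(m_1)=G(m_2)$, and the $a_1$-arrow starts at $m_3$.
- For $a_2$: in (9), $N(q')=G(m_3)$, and the $a_2$-arrow starts at $m_2$.

Now the word $f_6$ gives a closed chain
$$m\xrightarrow{b_1}r\xleftarrow{a_1}m^*\xrightarrow{b_3}r^*\xleftarrow{a_2}m .$$
By (11), the first two arrows show that $G(m)$ has index $d$ in $G(m^*)$. The last two give $G(m)\subset N(r^*)\subset G(m^*)$, so the same index is $d^2$. Hence $d=1$.

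*Step 4.* Put $N(m)=G(m)$ for every $M$-chamber $m$. Put $N(p)=G(m_1)$, and define $N$ in the same way on the other $P$-chambers. Then $N(C)$ is defined equivariantly for every chamber $C$, and it contains $G(C)$.

It does not change across any wall. For $t$ this is Step 1. For $a_i$ and $b_i$ it is (11) with $d=1$. For $k$ and $\ell_i$ it follows from
$$N(p)=N(q)=G(m_1)=G(m_2)=G(m_3).$$
The lifted tori have codimension two, so any two chambers are joined by a chain of wall crossings. Thus $N(C)$ is a single subgroup $N$, and equivariance makes it normal. ∎

### 5.3. The quotient $G/N$ is trivial

Let $\Gamma$ be the graph with vertices $P,Q,M$ whose edges are the ten seams. The manifold $X'=X\setminus\bigcup_f T_f$ is a graph of spaces over $\Gamma$. By van Kampen's theorem, killing the three block groups in $\pi_1(X')$ gives $\pi_1(\Gamma)$.

The surjection $\pi_1(X')\to G$ kills a small circle linking $T_f$, and this circle maps to the loop $f$ in $\Gamma$. The edges $b_1,k$ form a maximal tree. Therefore $G/N$ is a quotient of
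$$\Pi=\langle\, t,k,\ell_1,\ell_2,\ell_3,a_1,a_2,b_1,b_2,b_3\mid b_1,\ k,\ f_1,\dots,f_8\,\rangle .$$

**Lemma 6.** *$\Pi$ is trivial.*

*Proof.* Write $\ell=\ell_3$. The relators $f_1,f_3,f_2,f_4,f_5,f_8$ give, in turn,
$$\ell_1=1,\quad \ell_2=t^{-1},\quad b_2=t^{-1},\quad a_1=\ell t^{-1},\quad a_2=t^{-1}\ell^{-1},\quad b_3=t^2\ell .$$
The relators $f_6$ and $f_7$ say $b_3=a_1a_2$ and $b_3=a_2b_2^{-1}a_1$. They become
$$t^2\ell=\ell t^{-2}\ell^{-1},\qquad t^2\ell=t^{-1}\ell^{-1}t\ell t^{-1}.$$
Put $s=\ell t\ell^{-1}$. The two relations can be rewritten as
$$\ell^{-1}=s^2t^2,\qquad \ell^{-1}=t^3st^{-1}. \tag{12}$$
Comparing them gives
$$s^2=t^3st^{-3}. \tag{13}$$

Substitute the second formula of (12) into the identity $t\ell^{-1}=\ell^{-1}s$. This gives $tst^{-1}=st^{-1}s$. With $u=st^{-1}$, that equation reads
$$tut^{-1}=u^2 .$$
Since $s=ut$, we get $s^2=u^3t^2$ and $t^3st^{-3}=u^8t$. By (13), $t=u^5$. Thus $t$ commutes with $u$, so $u=u^2$. Hence $u=t=s=1$, and $\ell=1$ by (12). ∎

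### 5.4. The meridians vanish

We now know that $G=N$. So $G$ is abelian, equal to $H_1(X)$, and generated by meridians of sides.

For a seam $e$, let $[e]\in H_1(X)$ be the meridian of its tail. The meridian of its head is $-[e]$, so we set $[e^{-1}]=-[e]$. By (5), the circle $n_i$ in $T_f$ represents the class of the $i$-th letter of $f$. Every linear relation among the $n_i$ therefore holds among these classes.

- In $f_8$, $n_1=n_2+n_5$. So $[t]=[t]-[b_3]$, and $[b_3]=0$.
- In $f_6$ and $f_5$, $n_1+n_3=0$. So $[b_1]=0$, and then $[\ell_2]=0$.
- In $Q^\circ$ the meridians of $B_1,B_2,B_3$ add up to zero. So $[b_2]=0$.
- In $f_2,f_1,f_3$, $n_1+n_2+n_3=0$. This gives in turn $[k]=0$, $[\ell_1]=0$ and $[t]=0$.
- In $f_4$, $n_1+n_3=0$ and $n_2+n_4=2n_1$. So $[a_1]=[\ell_3]=0$.
- In $f_7$, $n_2+n_4=0$. So $[a_2]=0$.

All meridians vanish, and hence $\pi_1(X)=1$.

## 6. Proof of the theorem

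Since $X$ is simply connected and $\chi(X)=4$, we have $H_2(X)\cong\mathbb Z^2$. A simply connected symplectic 4-manifold has odd $b^+$, so $b^+=b^-=1$. In particular, the orthogonal complement of a class of positive square is negative definite.

Each torus $T_f$ has square zero and $\omega$-area zero. It is therefore null-homologous.

**Lemma 7.** *$X$ is spin.*

*Proof.* Call the seams $\ell_2,b_1,b_3$, and their sides, *marked*. The marked sides form the embedded surfaces
$$L_2\subset P,\qquad B_1\sqcup B_3\subset Q,\qquad D_{13}\sqcup D_{14}\sqcup D_{34}\subset M .$$
Each is characteristic. This is clear for $P$ and $Q$. For $M$, the class $D_{13}+D_{14}+D_{34}$ has intersection $-1$ with each of its components, $3$ with $D_{25}$, and $1$ with the other six sides, and the sides generate $H_2(M)$.

Hence each $V^\circ$ has a spin structure that extends over a meridian disc of a side exactly when that side is unmarked.

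Near a corner, compare this spin structure with the one defined by the coordinate framing of $(h_D,\theta_D,h_E,\theta_E)$. The latter extends over neither meridian disc. Their difference is thus the homomorphism $H_1(T^2)\to\mathbb Z/2$ that is $0$ on a marked meridian and $1$ on an unmarked one.

By (5), the coordinate framings of all the sectors of $U_f$ differ from the framing of $(\xi,\vartheta)$ by constant matrices. So they come from a single spin structure on $U_f$. On the $i$-th sector, the difference homomorphism $\mathbb Z^2\to\mathbb Z/2$ sends $n_i$ to $c_i$ and $n_{i+1}$ to $c_{i+1}$. Here $c_i=0$ if the $i$-th letter is marked, and $c_i=1$ otherwise. For $f_1,\dots,f_8$ the sequences $(c_i)$ are
$$011,\quad 110,\quad 101,\quad 1111,\quad 0101,\quad 0101,\quad 1101,\quad 11110 .$$
Comparing with the vectors in (G3), we find in every case that $c_i\equiv(c_1,c_2)\cdot n_i \pmod 2$ for all $i$. So all sectors of $U_f$ give the same homomorphism.

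It follows that the two spin structures induced on any wall agree near its three boundary tori. These tori generate the first homology of the wall, so the two structures are isomorphic. Gluing them gives a spin structure on $X\setminus\bigcup_fT_f$.

Therefore $w_2(X)$ is Poincaré dual, mod 2, to a sum of some of the tori $T_f$. These are null-homologous, so $w_2(X)=0$. ∎

*Proof of part 1.* The intersection form of $X$ is even, unimodular and indefinite of rank two, so it is the hyperbolic form. By Freedman's theorem, $X$ is homeomorphic to $S^2\times S^2$.

*Proof of part 2.* Identify classes with their Poincaré duals. We have $K_X^2=2\chi(X)+3\sigma(X)=8$. Adjunction for the surface $\Sigma$ of Proposition 1 gives $K_X\cdot\Sigma=16-8=8$. Also $\Sigma^2=[\omega]^2=[\omega]\cdot\Sigma=8$. Thus $K_X-[\Sigma]$ and $[\omega]-[\Sigma]$ are orthogonal to $[\Sigma]$ and have square zero. Both therefore vanish.

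*Proof of part 3.* Suppose $X$ is diffeomorphic to $(S^2\times S^2)\#\Theta$ for a homotopy 4-sphere $\Theta$, possibly $S^4$. Since $S^2\times S^2$ has an orientation-reversing diffeomorphism, we may assume that orientations are preserved, after reversing $\Theta$ if necessary.

The class $[\Sigma]=K_X$ is characteristic and has square 8. In the standard basis of $H_2(S^2\times S^2)$ it is therefore $\pm(2,2)$. This class is represented by an embedded torus, namely a smooth curve of bidegree $(2,2)$ missing the connected-sum ball. But $\Sigma$ is a connected symplectic surface of genus 9 in the same class. This contradicts the symplectic Thom conjecture. ∎
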